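\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dv}{div}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\H{\mathfrak H}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\B{\mathcal B}
\def\m{\mathbf m}
\def\fc{\mathfrak c}
\def\fn{\mathfrak n}
\def\Sb{\overline{\Sigma}}

\begin{document}

\title{Curves in Hilbert modular varieties of unbounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

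\begin{abstract}
We show that if a totally real field $K\neq\Q$ is the endomorphism algebra of a non-isotrivial abelian variety of dimension $[K:\Q]$ over $\C(t)$, then $K$ contains an irrational totally positive integer whose absolute trace is bounded by an absolute constant. In particular, a subfield of $\Q(\zeta_p)$ can occur only if its index is bounded. For fields without such an integer, whatever their degree, we determine the exceptional set in the Green--Griffiths--Lang conjecture: every entire curve in the Hilbert modular variety lies on one of finitely many modular or Shimura curves.
\end{abstract}

\maketitle

\section{Introduction}

We first recall a theorem of Rousseau and Touzet \cite{RT}. Let $K$ be a totally real field of degree $n\geq2$, let $L\subset K^2$ be an $\O_K$-lattice, and put $\Gamma=SL(L)$. The \emph{Hilbert modular variety} $Y$ is the compactification of $\Gamma\backslash\H^n$ by its cusps. For $L=\O_K^2$, it is proved in \cite{RT} that, once $n$ is fixed, the entire curves of $Y$ lie in a proper subvariety for all but finitely many $K$. The algebraic counterpart is in \cite{CRT}.

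This leaves two questions: what is the exceptional subvariety, and what happens as $n$ grows? Both concern abelian varieties. A rational curve of $Y$ outside the proper special subvarieties is essentially an abelian variety over $\C(t)$ with endomorphism algebra $K$. The geometric form of Coleman's conjecture (see \cite{OSZ} for the arithmetic one) says that only finitely many fields occur in a given dimension.

When the dimension varies, infinitely many fields occur. The field $\Q(\zeta_p+\zeta_p^{-1})$ does for every prime $p\geq5$ \cite{TTV}; see \cite{Mes,LL} for other families. Ellenberg \cite{Ell} constructed Jacobians with real multiplication by the subfields of index $4$, $6$, $8$ and $10$ of $\Q(\zeta_p)$. So a large discriminant cannot be the obstruction. Our first result gives one which does not involve the dimension.

The \emph{absolute trace} of $\alpha\in K$ is $\frac1n\operatorname{Tr}_{K/\Q}\alpha$. For a proper subfield $k$ of $K$, let $\gap(K/k)$ be the least absolute trace of a totally positive integer of $K$ which is not in $k$. For the real cyclotomic fields above, the integer $2+\zeta_p+\zeta_p^{-1}$ shows that $\gap(K/\Q)<2$.

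We say that $K$ \emph{occurs in genus $g$} if there is a non-isotrivial abelian variety $A$ of dimension $[K:\Q]$, over the function field $F$ of a complex curve of genus at most $g$, with $\End(A)\otimes\Q=\End(A_{\overline F})\otimes\Q=K$. Nothing is assumed about the places of bad reduction.

\begin{thma}
Let $k$ be a totally real field and $g\geq0$. There is a constant $H=H(k,g)$ such that every totally real field $K\supsetneq k$ which occurs in genus $g$ satisfies $\gap(K/k)\leq H$.
\end{thma}

For $k=\Q$ and $g=0$ the constant is absolute. It follows that the known cyclotomic examples are the only ones, up to a bounded index.

\begin{corollary}\label{cyclo}
For every $g$ there is a constant $m(g)$ such that, for all primes $p$, every totally real subfield $K\neq\Q$ of $\Q(\zeta_p)$ which occurs in genus $g$ has index at most $m(g)$.
\end{corollary}

We now pass to entire curves. Theorem A is a consequence of the following description of the exceptional set.

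\begin{thmb}
Let $k$ be a totally real field and $g\geq 0$. There is a constant $H=H(k,g)$ with the following property. If $K\supsetneq k$ and $\gap(K/k)>H$, then there is a finite union $Z\subset Y$ of special subvarieties of dimension $[k:\Q]$ which contains all entire curves of $Y$ and all curves of geometric genus at most $g$.
\end{thmb}

\begin{corollary}\label{exc}
If $\gap(K/\Q)$ exceeds an absolute constant, then every entire curve of $Y$ lies on one of finitely many rational or elliptic special curves. Moreover, for given $n$ and $g$, all but finitely many fields $K$ of degree $n$ satisfy the conclusion of Theorem B for some proper subfield $k$, and so do not occur in genus $g$.
\end{corollary}

The second statement contains the theorem of \cite{RT} recalled above. The first step of the proof needs no assumption on $K$.

\begin{thmc}
For every $g$ there is a constant $H_0(g)$ with the following property. Let $Y$ be any Hilbert modular variety, and $f$ a non-constant holomorphic map to $Y$ from $\C$ or from a compact curve of genus at most $g$. Then the monodromy group of $f$ contains two elements $\pm a,\pm b$ with no common eigenvector, such that all conjugates of $\tr a$, $\tr b$ and $\tr ab$ are at most $H_0(g)$ in absolute value.
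\end{thmc}

Hyperbolicity in high level goes back to Freitag \cite{Fre} and Nadel \cite{Nad}; see also \cite{Bru}. The closest work is that of Hwang and To \cite{HT} and of Bakker and Tsimerman \cite{BT1,BT2}. From them we take the principle that a curve has little area near a cusp, a diagonal or a conjugate diagonal which has a wide embedded neighbourhood. Their uniformity results, like the recent theorem of Looper and Yap on torsion \cite{LY}, concern a fixed dimension. Guo, Hou and Xie \cite{GHX} have just proved the Green--Griffiths--Lang conjecture for surfaces, using a geometric inequality of Vojta type due to OpenAI. These general results do not say that the exceptional set is special.

To remove the dimension we use three tools. Averaging over the embeddings of $K$ lets the product formula replace estimates of injectivity radii. The finite Assouad--Nagata dimension of surfaces \cite{BBE} produces short loops with irreducible monodromy. Finally, neighbourhoods of special subvarieties overlap near a cusp, with no bound on the multiplicity, and we separate them by lowering the cusp.

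Our results have limits. We do not compute $H$, and it depends on the genus rather than on the gonality. Since it also depends on $k$, we do not show that a field which occurs is \emph{generated} by integers of bounded absolute trace, unless it has no subfield other than $\Q$. We do not improve the constant $n$ in the Second Main Theorem of \cite{RT}.

\section{Averaging along a curve}

\subsection{The cusps}
We write $\av$ for the mean over the $n$ embeddings $\sigma:K\to\R$, and $|\fc|=\operatorname{Norm}(\fc)^{1/n}$ for a fractional ideal $\fc$. Thus
\begin{equation}\label{prod}
\av\log|\sigma(\alpha)|\geq\log|\fc|\qquad(0\neq\alpha\in\fc).
\end{equation}

The half-plane $\H$ has curvature $-1$ and distance $d$. A point $x=h\cdot i$, with $h\in SL_2(\R)$, defines the operator norm $\|a\|_x=\|h^{-1}ah\|$ on $M_2(\R)$. We have $\|a\|_{x'}\leq e^{d(x,x')}\|a\|_x$, and $\|a\|_x=e^{d(x,ax)/2}$ if $\det a=1$. The elementary matrix $E_{12}$ has norm $1/\Im x$. For $x\in\H^n$ and $a\in M_2(K)$, put $\|a\|_x=\max_\sigma\|\sigma(a)\|_{x_\sigma}$.

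Let $\M=\End_{\O_K}(L)$. Given a cusp $\kappa\in\P^1(K)$, choose a nilpotent $N\in M_2(K)$ with kernel $\kappa$. Put $\fc(N)=\tr(N\M)$ and
$$y_\sigma=1/\|\sigma(N)\|_{x_\sigma},\qquad U_\kappa=|\fc(N)|\prod_\sigma y_\sigma^{1/n},\qquad U=\sup_\kappa U_\kappa .$$
Then $U_\kappa$ does not depend on $N$. It is a power of Siegel's distance to the cusp.

\begin{lemma}\label{cusp}
If $\kappa\neq\kappa'$, then $U_\kappa U_{\kappa'}\leq1$. If $M_2(K)$ has a basis in $\M$ with norms at most $t$ at $x$, then $U(x)\leq t$.
\end{lemma}

\begin{proof}
The order $\M$ is self-dual for the trace form, so $N\in\fc(N)\M$. Apply \eqref{prod} to the non-zero element $\tr NN'\in\fc(N)\fc(N')$. For the second claim, apply it to a non-zero $\tr Na\in\fc(N)$, with $a$ in the basis.
\end{proof}

\subsection{The curve}
From now on $\Sb$ is either $\C$ or a compact curve of genus at most $g$, and $f:\Sb\to Y$ is holomorphic and non-constant. Away from the discrete preimage of the cusps and elliptic points, $f$ lifts locally to $\H^n$, with monodromy $\rho$ in $\Gamma/\pm1$. The lift extends across the points with trivial local monodromy. Let $S$ be the set of remaining points and $\Sigma=\Sb\setminus S$.

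As $f$ is non-constant, $\Sigma=\Lambda\backslash\H$ is hyperbolic. We obtain an equivariant map $f=(f_\sigma):\H\to\H^n$. By the Schwarz lemma, the monodromy at a point of $S$ is either unipotent up to sign, or elliptic in every embedding.

Gradients, Laplacians and the area $dA$ are those of the hyperbolic metric. We identify functions with densities, invariant objects on $\H$ with objects on $\Sigma$, and functions on $\H^n$ with their pull-backs by $f$. Put
$$\omega_\sigma=\|df_\sigma\|^2\leq1,\qquad \omega=\av\omega_\sigma .$$
The functions $y_\sigma$ are harmonic and $-\Delta\log y_\sigma=|\nabla\log y_\sigma|^2=\omega_\sigma$. Hence
\begin{equation}\label{U}
\Delta\log U_\kappa=-\omega,\qquad|\nabla\log U_\kappa|^2\leq\omega .
\end{equation}

Inequalities between Laplacians are meant in the sense of distributions. We use the chain rule for locally Lipschitz functions whose Laplacian is a measure. We also use Kato's inequality: if $u$ is the maximum of finitely many $u_j$, and $\Delta u_j\geq\nu$ on $\{u_j=u\}$, then $\Delta u\geq\nu$.

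For a parabolic point $c$ of $\Lambda$ above $S$, let $h_c$ be the imaginary part in a coordinate of $\H$ in which the stabilizer of $c$ is generated by $\zeta\mapsto\zeta+1$. The horoballs $\{h_c>1\}$ are disjoint. Near the puncture, $h_c=\frac1{2\pi}\log\frac1{|q|}$ for a local coordinate $q$.

Let $\eta$ be the convex function which vanishes on $(-\infty,1]$ and has $\eta''=1_{[1,2]}$. If $W>0$ is superharmonic and $|\nabla W|\leq W$, then
\begin{equation}\label{eta}
\Delta\eta(W)\leq4\cdot1_{\{W>1\}}+1_{\{W\geq2\}}\Delta W .
\end{equation}

\subsection{The mean}
We attach a number $\m(\mu)\in[0,\infty]$ to each positive, locally finite measure $\mu$ on $\Sb$. If $\Sb$ is compact, it is $\mu(\Sb)/\operatorname{area}(\Sigma)$.

If $\Sb=\C$, we follow the construction of Ahlfors currents \cite{McQ}. Let $w_t=(t-\log^+|z|)^+$ and $T(t)=\int w_t\,dA$. Fix an ultrafilter on $(1,\infty)$ containing the complement of every set on which $\int dt/t$ is finite. Then $\m(\mu)$ is the limit of $T(t)^{-1}\int w_t\,d\mu$ along this ultrafilter. In both cases $\m(1)=1$. We write $\delta_S$ for the counting measure of $S$.

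\begin{lemma}\label{mean}
Let $\mu,\mu'$ be positive measures on $\Sigma$, with $\mu'$ locally finite on $\Sb$.
\begin{enumerate}
\item If a bounded vector field $X$ satisfies $\dv X\geq\mu-\mu'$, then $\m(\mu)\leq\m(\mu')$.
\item If $\Phi\geq0$ and $\Delta\Phi\leq\mu'-\mu$, then $\m(\mu)+\m(\delta_{S'})\leq\m(\mu')$. Here $S'\subset S$ is any set of punctures near which $\Phi\geq h_c-O(1)$.
\item If $S\neq\emptyset$, then $\frac1{2\pi(2g+1)}\leq\m(\delta_S)\leq4$.
\item Let $\lambda\geq1$ be continuous, with $\log\lambda=O(\log h_c)$ at each puncture. If $\Delta\log\lambda\geq\frac14\lambda^2-\mu'$, then $\m(\lambda^2)\leq4\m(\mu')+32\pi$.
\end{enumerate}
The measures $\mu$ and $\lambda^2dA$ in these statements are locally finite on $\Sb$.
\end{lemma}

\begin{proof}
We treat $\Sb=\C$. In the compact case one replaces $w_t$ by $1$, and uses the Gauss--Bonnet formula in (3).

(1) Test against $w_t$. The punctures can be cut off by functions whose gradients tend to $0$ in $L^1$. By the Cauchy--Schwarz inequality,
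$$\int|\nabla w_t|\,dA\leq(2\pi tT'(t))^{1/2}.$$
On the set where $tT'\geq\epsilon T^2$ we have $\int dt/t\leq\epsilon^{-1}\int T'/T^2<\infty$. So the error is $o(T)$ along the ultrafilter.

(2) Near a puncture, let $p$ be a subharmonic potential of $\mu'$. Then $\Phi-p$ is superharmonic and bounded below, so it extends, with an atom of mass at least $1$ at the points of $S'$. Thus $\Delta\Phi\leq\mu'-\mu-\delta_{S'}$ on $\C$. Jensen's formula gives
$$\int w_t\,\Delta\Phi=\int_0^{2\pi}\Phi(e^{t+i\theta})\,d\theta-O(1)\geq-O(1).$$

(3) For the upper bound, apply (2) to $\sum_c\eta(h_c)$. For the lower bound, write the hyperbolic metric as $\varpi|dz|$. The Riesz measure of $\log\varpi$ is $dA-2\pi\delta_S$, so
\begin{equation}\label{taut}
T(t)-2\pi\int w_t\,\delta_S=\int_0^{2\pi}\log\varpi(e^{t+i\theta})\,d\theta+O(1).
\end{equation}
By concavity of the logarithm, the right side is at most $\pi\log T''+O(1)$. Moreover $T''\leq T^4$ outside a set of finite measure. Hence $2\pi\m(\delta_S)\geq1$.

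(4) The function $\log\lambda+p$ extends subharmonically across a puncture, so the inequality holds on $\C$. Put $I(t)=\int w_t\lambda^2dA$. We apply Jensen's formula to $\log\lambda=\log(\lambda\varpi)-\log\varpi$, and use concavity for the first term and \eqref{taut} for the second. This gives
$$\tfrac14I\leq\int w_t\,d\mu'+\pi\log I''+2\pi\int w_t\,\delta_S+O(1).$$
Since $I''\leq I^4$ outside a set of finite measure, (3) concludes the proof.
\end{proof}

\section{Short loops}

In this section $K$ is arbitrary. A subgroup of $SL_2(K)$ is \emph{reducible} if it has a fixed point in $\P^1(\overline K)$. A pair $a,b$ generates a reducible group exactly when $\tr[a,b]=2$.

\begin{lemma}\label{red}
Let $\Lambda'$ be a subgroup of $\Lambda$, with a given set of generators. If $\rho(\Lambda')$ is reducible, there is a $\Lambda'$-invariant vector field $X$ on $\H$ with $|X|\leq1$ and $\dv X=\omega$. Otherwise, two products of at most two generators have irreducible monodromy.
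\end{lemma}

\begin{proof}
In the first case, each real conjugate of $\rho(\Lambda')$ fixes a point $P$ of $\H$ or a boundary point, which we move to $\infty$. Accordingly we take the gradient of $2\log\cosh\frac12d(f_\sigma,P)$ or of $-\log\Im f_\sigma$. We then average over $\sigma$.

In the second case, suppose that any two generators have a common fixed point. Then three of them, $a,b,c$, have fixed sets $\{p,q\}$, $\{q,r\}$, $\{r,p\}$, with $p,q,r$ distinct. The product $ab$ fixes neither $p$ nor $r$.
\end{proof}

\subsection{A lower bound for the area}

\begin{proposition}\label{area}
There is a constant $c_0>0$, depending only on $g$, such that $\m(\omega)\geq2c_0$.
\end{proposition}

\begin{proof}
Suppose first that $S=\emptyset$, so that $\Sigma$ is compact. If some $f_\sigma$ were constant, $\rho(\Lambda)$ would be reducible, and Lemma \ref{red} would give $\omega=0$. So each $\int\omega_\sigma\,dA$ is a positive multiple of $2\pi$, and $\m(\omega)\geq1/(2g-2)$.

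If $S\neq\emptyset$, it suffices by Lemma \ref{mean}(3) to prove $\m(\delta_S)\leq C\,\m(\sqrt\omega)$ with $C$ absolute. Let $\alpha$ run over the cusps, or else over the elliptic points of $\Gamma$ in $\H^n$. Put $E_\alpha=\sum h_c$, the sum being over the points $c$ whose local monodromy fixes $\alpha$. Let $t=5e^8$. We shall show that $E_\alpha$ is finite, and construct an equivariant, locally finite family $\chi_\alpha:\H\to[0,1]$ such that
\begin{equation}\label{cut}
\chi_\alpha=1\text{ on }\{E_\alpha\geq t\},\qquad\chi_\alpha\chi_{\alpha'}=0\text{ for }\alpha\neq\alpha',\qquad|\nabla\chi_\alpha|\leq C\sqrt\omega .
\end{equation}

Grant this for the moment. The function $E_\alpha$ is harmonic, with $|\nabla E_\alpha|\leq E_\alpha$. Let $\nu$ be the Laplacian of $\Phi=\sum(E_\alpha-t)^+$. The bounded field $X=-\sum\chi_\alpha\nabla\min(E_\alpha,t)$ satisfies $\dv X\geq\nu-Ct\sqrt\omega$. Let $S'$ be the set of punctures of the type considered. Lemma \ref{mean}(1) and (2) then give
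$$\m(\delta_{S'})\leq\m(\nu)\leq Ct\,\m(\sqrt\omega).$$

To construct $\chi_\alpha$, note that the $h_c$ are Poisson kernels at distinct points. By the Riesz--Herglotz representation, a positive superharmonic function which dominates each $\epsilon_ch_c$ dominates $\sum\epsilon_ch_c$.

\emph{Cusps.} Let the monodromy at $c$ be $\pm(1+N)$, with $N$ of kernel $\kappa$. The Schwarz lemma gives $y_\sigma\geq h_c$, and $|\fc(N)|\geq1$, so $U_\kappa\geq h_c$. By \eqref{U}, $U_\kappa$ is superharmonic, whence $U_\kappa\geq E_\kappa$. We take $\chi_\kappa=\min(1,\log^+U_\kappa)$.

\emph{Elliptic points.} For an elliptic point $P$, put $D_\sigma=-\log\tanh\frac12d(f_\sigma,P_\sigma)$. It is positive and superharmonic, or identically $+\infty$. Suppose that the monodromy at $c$ is a rotation $a$ about $P$, of angles $2\pi\theta_\sigma$ with $0<\theta_\sigma<1$. In the disc centred at $P_\sigma$, the map $f_\sigma$ is $q^{\theta_\sigma}$ times a holomorphic function bounded by $1$. Therefore
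$$D_\sigma\geq2\pi\theta_\sigma h_c\geq\epsilon_\sigma(c)h_c,\qquad\epsilon_\sigma(c)=\sigma(4-\tr^2a)^{1/2}\in(0,2].$$
So $D_\sigma\geq\sum\epsilon_\sigma(c)h_c$. As $P$ has finite stabilizer and $f$ is non-constant, $E_P$ is finite. By \eqref{prod}, $\av\log\epsilon_\sigma(c)\geq0$. If $E_P\neq0$, concavity of the logarithm gives
$$\av\log^+\frac{2E_P}{D_\sigma}\leq\sum_c\frac{h_c}{E_P}\av\log\frac2{\epsilon_\sigma(c)}\leq\log2 .$$

Put $\varphi_P=\av\log^+(2t/D_\sigma)$ and $\chi_P=\min(1,(2-\varphi_P)^+)$. The first condition in \eqref{cut} follows from the last inequality. The third follows from $|\nabla D_\sigma|\leq\sqrt{\omega_\sigma}\sinh D_\sigma$.

For the second, suppose that $\varphi_P,\varphi_{P'}<2$ at some point, with $P\neq P'$. Put $l_\sigma=\log^+(2t/\min(D_\sigma,D'_\sigma))$, so that $\av l_\sigma<4$. From $\sinh d(f_\sigma,P_\sigma)\leq1/D_\sigma$, and the same bound for $P'$, we get $\sinh d(P_\sigma,P'_\sigma)\leq2e^{2l_\sigma}/t$. The geometric mean of these numbers is less than $1/2$. If $a,b\in\Gamma$ are rotations about $P,P'$, then
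$$\sigma(\tr[a,b]-2)=4\sin^2(\pi\theta_\sigma)\sin^2(\pi\theta'_\sigma)\sinh^2d(P_\sigma,P'_\sigma).$$
So $\tr[a,b]-2$ is a non-zero integer of norm less than $1$, which is absurd.
\end{proof}

\subsection{Irreducible monodromy}
For $R>0$, let $\N\subset\H$ be the set of points moved by at most $R$ by two elements of $\Lambda$ with irreducible monodromy.

\begin{proposition}\label{short}
There is a constant $R$, depending only on $g$, such that $\m(1_\N)\geq c_0$.
\end{proposition}

\begin{proof}
We use the following theorem \cite{BBE}. There is a constant $c_g$ such that, for every $s>0$, every complete Riemannian surface of genus at most $g$ is covered by three families of sets $A_i$ of diameter at most $c_gs$, where two sets of the same family are at distance more than $s$. (It is proved for the class of weighted graphs of genus at most $g$, and passes to surfaces by approximation.)

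Normalizing the functions $(1-3d(\cdot,A_i)/s)^+$, we obtain a locally finite partition of unity $(\varphi_i)$ on $\Sigma$ with $\sum|\nabla\varphi_i|\leq18/s$. Take $s=18/c_0$. Each $\varphi_i$ is supported in a ball of radius $R_0=(c_g+1)s$. The image in $\Lambda$ of the fundamental group of this ball is generated by elements moving a lift of the centre by at most $2R_0$.

Put $R=6R_0$. By Lemma \ref{red}, either the ball lies in $\N$, or it carries a field $X_i$ with $|X_i|\leq1$ and $\dv X_i=\omega$. Summing over the balls of the second kind,
$$\dv\sum\varphi_iX_i\geq\omega-1_\N-c_0 .$$
We conclude by Lemma \ref{mean}(1) and Proposition \ref{area}.
\end{proof}

\begin{proof}[Proof of Theorem C]
The set $\N$ is not empty. Let $a,b$ be the monodromies attached to $z\in\N$. By the Schwarz lemma, $a$, $b$ and $ab$ move each $f_\sigma(z)$ by at most $2R$. So we may take $H_0=2\cosh R$.
\end{proof}

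\section{Small special subvarieties}

We now fix $k$, of degree $r$, and assume that $\gap(K/k)>H$. We shall use three large parameters $\ell$, $J$, $H$, chosen in this order. Each is large in terms of $k$, $g$ and the preceding ones. Constants $C$ depend only on $k$, $g$ and the parameters shown as indices. \emph{No constant depends on $K$.}

An integer of $K$ whose conjugates are bounded by some $C_{\ell,J}$ lies in $k$, because adding a rational integer makes it totally positive. We write $\sigma\sim\tau$ if $\sigma$ and $\tau$ induce the same place $v$ of $k$.

\subsection{Quaternion algebras}
Consider the irreducible pairs $a,b\in\Gamma$ for which all conjugates of $\tr a$, $\tr b$, $\tr ab$ are bounded by $H_0$. These traces lie in a finite subset of $\O_k$ which does not depend on $K$. The elements $1,a,b,ab$ are a basis of $M_2(K)$. They span a quaternion algebra $B$ over $k$, and an order $\O_k[a,b]\subset\M$ which is determined up to isomorphism by the three traces.

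Let $\B$ be the set of these algebras. The pairs with given traces form a closed orbit, so $\B$ is a finite union of $\Gamma$-conjugacy classes \cite[Theorem 6.9]{BHC}.

For $B\in\B$ and $\sigma\sim\tau$, a unique $\iota_{\sigma\tau}\in PGL_2(\R)$ conjugates $\sigma|_B$ to $\tau|_B$. It acts on $\H$ as a holomorphic or antiholomorphic isometry. Put
$$d_{\sigma\tau}(x)=d(\iota_{\sigma\tau}x_\sigma,x_\tau),\qquad d_B=\max_{\sigma\sim\tau}d_{\sigma\tau}.$$
We call $B$ \emph{direct} if all $\iota_{\sigma\tau}$ are holomorphic. In that case $\{d_B=0\}\simeq\H^r$ uniformizes a special subvariety of $Y$. The set $Z$ of Theorem B is the union of the closures of these finitely many subvarieties.

\begin{lemma}\label{equal}
If $B,B'\in\B$ have $k$-bases in $\M$ with norms at most $C_{\ell,J}$ at the same point, then $B=B'$.
\end{lemma}

\begin{proof}
The traces of the products of basis elements are integers with bounded conjugates, so they lie in $k$. An element of $M_2(K)$ whose trace pairing with $B$ takes values in $k$ belongs to $B$.
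\end{proof}

\begin{lemma}\label{siegel}
There is an integer $M\geq1$, depending only on $k$ and $g$, with the following property. If $B$ is direct and $d_B(x)\leq3\ell+4$, then one of the following holds.
\begin{enumerate}
\item $B$ has a $k$-basis in $\M$ with norms at most $C_\ell$ at $x$.
\item After a change of coordinates in $GL_2^+(K)$, we have $B=M_2(k)$, all $ME_{ij}$ lie in $\M$, and for some $u\geq1$ and all $\sigma$,
$$C_\ell^{-1}u\leq\Im x_\sigma\leq|x_\sigma|\leq C_\ell u .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choosing one embedding above each place of $k$ gives a point $p\in\H^r$. Since $d_B(x)$ is bounded, it suffices to prove the estimates at $p$. If $B$ is a division algebra, the units of norm one of $\O_k[a,b]$ act cocompactly on $\H^r$. Conjugating $1,a,b,ab$ by such a unit gives (1).

Otherwise some $h\in GL_2(K)$ conjugates $B$ to $M_2(k)$. As $B$ is direct, the sign of $\sigma(\det h)$ depends only on $\sigma|_k$. Multiplying $h$ by an element of $GL_2(k)$, we can make $\det h$ totally positive, and make the image of $\O_k[a,b]$ belong to a fixed finite list of orders. By reduction theory, a unit of this order followed by one of finitely many elements of $SL_2(k)$ brings $p$ into a fixed Siegel set. This gives (2).
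\end{proof}

\subsection{Cones at the cusps}
A \emph{ray} is a line $\fn=kN$, where $N\in\M$ is conjugate to $E_{12}$ under $GL_2^+(K)$ and $M^2\in\fc(N)$. Let $\kappa$ be its cusp. For a place $v$ of $k$, let $m_v\leq u_v\leq\bar y_v$ be the minimum, the geometric mean and the arithmetic mean of the $y_\sigma$ with $\sigma$ above $v$. Put
$$U_\fn^-=|\fc(N)|\prod_vm_v^{1/r},\qquad U_\fn^+=|\fc(N)|\prod_v\bar y_v^{1/r}.$$
These functions do not depend on the generator of $\fn$, and $U_\fn^-\leq U_\kappa\leq U_\fn^+$.

Let $Q=e^{3\ell+5}$. The \emph{cone} of $\fn$ is the open set where $U_\kappa>4Q$ and $y_\sigma<Qy_\tau$ for all $\sigma\sim\tau$. On it we have $U=U_\kappa$ and $U_\fn^+\leq QU_\fn^-$.

\begin{lemma}\label{cone}
Let $\fn\neq\fn'$ be rays with the same cusp. Then $U^+_{\fn'}>2QU$ on the cone of $\fn$. In particular, the cones are pairwise disjoint.
\end{lemma}

\begin{proof}
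Write $N=\alpha N'$. Then $M^2\alpha$ is a totally positive integer and $y'_\sigma=\sigma(\alpha)y_\sigma$. Let $\bar\alpha_v$ be the mean of the conjugates of $\alpha$ above $v$. Since $1\leq|\fc(N)|,|\fc(N')|\leq M^2$, we have on the cone
$$U_{\fn'}^+\geq M^{-2}Q^{-1}U\prod_v\bar\alpha_v^{1/r}.$$
If the inequality of the lemma fails, then $\prod\bar\alpha_v\leq C_\ell$. By Dirichlet's theorem there is a unit $\epsilon$ of $k$ for which $M^2\epsilon^2\alpha$ has absolute trace at most $C_\ell$. So $\alpha\in k$, a contradiction. Cones at different cusps are disjoint by Lemma \ref{cusp}.
\end{proof}

In case (1) of Lemma \ref{siegel}, we have $U(x)\leq C_\ell$. In case (2), $kE_{12}$ is a ray and $U_\infty(x)$ lies between $C_\ell^{-1}u$ and $C_\ell u$. Using Lemma \ref{cusp}, we obtain the following for $B$ direct and $d_B(x)\leq3\ell+4$.
\begin{itemize}
\item[(a)] If $U(x)\leq J$, then $B$ has a $k$-basis in $\M$ with norms at most $C_{\ell,J}$ at $x$.
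\item[(b)] If $U(x)>J/2$, then case (2) holds and $x$ lies in the cone of $kE_{12}$.
\end{itemize}

\subsection{Lowering the cusps}
On a cone, for $\sigma$ above $v$, put
$$t_v=Ju_v/U,\qquad\tilde y_\sigma=y_\sigma-(m_v-t_v)^+ .$$
The ratio $y_\sigma/\tilde y_\sigma$ does not depend on the generator of the ray. It lies between $1$ and $\max(1,QU/J)$, and equals $1$ where $U\leq J$. We extend it by $1$ to all of $\{U\leq J\}$.

For $B$ direct and $\sigma\sim\tau$, we can then define on $\Omega_B=\{d_B<3\ell\}$ the function
$$\beta_{\sigma\tau}=\log\Big(2\sinh\frac{d_{\sigma\tau}}2\Big)+\frac12\log\frac{y_\sigma y_\tau}{\tilde y_\sigma\tilde y_\tau}.$$
In the coordinates of (b), with the generator $E_{12}$, it becomes
\begin{equation}\label{beta}
\beta_{\sigma\tau}=\log|x_\sigma-x_\tau|-\tfrac12\log(\tilde y_\sigma\tilde y_\tau).
\end{equation}
Let $T_B\subset\Omega_B$ be the set where all $\beta_{\sigma\tau}\leq\ell$. On it $d_B\leq2\ell+1$, so it is closed in $\H^n$.

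\begin{proposition}\label{sep}
The sets $T_B$ are pairwise disjoint and form a locally finite family.
\end{proposition}

\begin{proof}
Over a compact set, Lemma \ref{siegel} gives bases of bounded norm in the lattice $\M$. This proves local finiteness.

Let $x\in T_B\cap T_{B'}$. If $U(x)\leq J$, then $B=B'$ by (a) and Lemma \ref{equal}. Otherwise use the coordinates of (b) for $B$, in which $t_v\leq C_{\ell,J}$. Choose $\tau$ above $v$ with $y_\tau=m_v$. Then $\tilde y_\tau\leq t_v$, and
$$\tilde y_\sigma-\tilde y_\tau\leq|x_\sigma-x_\tau|\leq e^\ell(\tilde y_\sigma\tilde y_\tau)^{1/2}.$$
So all $\tilde y_\sigma$ are bounded, and $|x_\sigma-x_\tau|\leq C_{\ell,J}$ for all $\sigma\sim\tau$. The same holds for the coordinates $x'$ attached to $B'$.

By Lemma \ref{cone} the two rays coincide. Hence $x'=\alpha(x+\gamma)$ with $\alpha\in k$ and $\gamma\in K$. Both $\Im x_\sigma$ and $\Im x'_\sigma$ are comparable to $U(x)$, so the conjugates of $\alpha^{\pm1}$ are at most $C_\ell$. It follows that $|\sigma(\gamma)-\tau(\gamma)|\leq C_{\ell,J}$ for $\sigma\sim\tau$.

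The elementary matrix $E'_{11}$ of the second coordinate system is $E_{11}+\gamma E_{12}$. So $M^2\gamma=\tr(ME'_{11}\cdot ME_{21})$ is an integer. After subtracting a suitable element of $\O_k$, all its conjugates are at most $C_{\ell,J}$. Thus $\gamma\in k$ and $B=B'$.
\end{proof}

\section{A metric estimate}

\subsection{The cost of lowering}
We return to the curve. The lowered heights are not harmonic, but their Laplacians are bounded by a single measure of small mean.

\begin{proposition}\label{mu}
There is a positive measure $\mu$ on $\Sigma$, locally finite on $\Sb$, with $\m(\mu)\leq C_\ell J^{-1/2}$, such that $\Delta\tilde y_\sigma\leq\tilde y_\sigma\mu$ on the cones for all $\sigma$.
\end{proposition}

\begin{proof}
Let $\nu_v=-\Delta m_v\geq0$. We have $\Delta\log t_v\leq\omega$ and $|\nabla\log t_v|^2\leq4r\omega$, so $\Delta t_v\leq5r\omega t_v$. By Kato's inequality,
$$\Delta\tilde y_\sigma\leq1_{\{m_v\geq t_v\}}(\nu_v+5r\omega t_v).$$
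Where $m_v\geq t_v$, we have $\tilde y_\sigma\geq t_v$ and $U\geq J$. So we may take
$$\mu=1_{\{U\geq J\}}\Big(5r\omega+\sum_v\nu_v/t_v\Big)$$
on the cones, and $\mu=0$ elsewhere.

By \eqref{U}, $\Delta\sqrt{U_\kappa}\leq-\frac14\omega\sqrt{U_\kappa}$. Applying \eqref{eta} and Lemma \ref{mean}(2) to $\sum_\kappa\eta(\sqrt{U_\kappa})$ gives $\m(1_{\{U\geq J\}}\omega)\leq16J^{-1/2}$.

For the second term, put
$$W_\kappa=\min\Big(2QU_\kappa,\ \inf_\fn\,(U_\fn^++U_\fn^-)\Big),$$
where $\fn$ runs over the rays with cusp $\kappa$. As a function of $(y_\sigma)$, this is concave, increasing and homogeneous of degree one. So along the curve it is superharmonic, with $|\nabla W_\kappa|\leq W_\kappa$. Also $U_\kappa\leq W_\kappa\leq2QU_\kappa$. The same argument applied to $\sum_\kappa\eta(W_\kappa/2Q)$ gives
$$\m\Big(-\sum_\kappa1_{\{U_\kappa>4Q\}}\Delta W_\kappa\Big)\leq8Q .$$

On the cone of $\fn$, Lemma \ref{cone} shows that $W_\kappa=U_\fn^++U_\fn^-$. By concavity of the geometric mean,
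$$-\Delta W_\kappa\geq-\Delta U_\fn^-\geq\frac{U_\fn^-}r\sum_v\frac{\nu_v}{m_v}\geq\frac J{rQ}\sum_v\frac{\nu_v}{t_v}.$$
So the second term has mean at most $8rQ^2/J$.
\end{proof}

We must also bound the derivatives of all the lowered heights at once. We do so with a negatively curved metric, in the manner of Ahlfors. On the cones, for $\sigma\sim\tau$, put
$$\lambda_{\sigma\tau}=\frac{|\nabla(y_\sigma-y_\tau)|}{(\sqrt{\tilde y_\sigma}+\sqrt{\tilde y_\tau})^2}\leq\max(1,QU/J).$$

\begin{proposition}\label{lambda}
There is a continuous function $\lambda\geq1$ on $\Sigma$ such that $\lambda\geq\lambda_{\sigma\tau}$ wherever a cone meets some $\Omega_B$, and $\m(\lambda^2)\leq C+4\m(\mu)$ with $C$ absolute.
\end{proposition}

\begin{proof}
Let $p=\sqrt{\tilde y_\sigma}$ and $q=\sqrt{\tilde y_\tau}$. Proposition \ref{mu} gives $\Delta p\leq\frac12p\mu-|\nabla p|^2/p$, and likewise for $q$. Since $y_\sigma-y_\tau=p^2-q^2$, we obtain
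$$-2\Delta\log(p+q)\geq2\,\frac{|\nabla p|^2+|\nabla q|^2}{(p+q)^2}-\mu\geq\tfrac12\lambda_{\sigma\tau}^2-\mu .$$
The numerator of $\lambda_{\sigma\tau}$ is the hyperbolic norm of a holomorphic $1$-form. Unless this form vanishes identically, we therefore have
$$\Delta\log\lambda_{\sigma\tau}\geq\tfrac12\lambda_{\sigma\tau}^2-1-\mu .$$

By convolution on $\H$, choose a smooth invariant function $\chi$ with values in $[0,1]$, equal to $1$ on $\bigcup f^{-1}(\Omega_B)$ and supported in the $2$-neighbourhood of this set. We can arrange that $|\nabla\chi|^2+|\Delta\chi|\leq C_1$, an absolute constant. By (b), a point of its support lies in a cone or satisfies $U\leq J/2$.

Put $C_2=2\sqrt{1+C_1}$. Let $\lambda$ be the maximum of $C_2$ and the $\chi\lambda_{\sigma\tau}$ on the cones, and $C_2$ elsewhere. It is continuous. Where $\chi\lambda_{\sigma\tau}\geq C_2$, we have
$$\Delta\log(\chi\lambda_{\sigma\tau})\geq\tfrac12\lambda_{\sigma\tau}^2-1-C_1\chi^{-2}-\mu\geq\tfrac14(\chi\lambda_{\sigma\tau})^2-\mu .$$
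So $\Delta\log\lambda\geq\frac14\lambda^2-\frac14C_2^2-\mu$ on $\Sigma$. As $\log U$ is $1$-Lipschitz, $\log\lambda=O(\log h_c)$ at each puncture. Lemma \ref{mean}(4) applies.
\end{proof}

\subsection{Proof of Theorem B}
Suppose that $f(\H)$ is not contained in $\{d_B=0\}$ for any direct $B$. We shall contradict Proposition \ref{short}.

\subsubsection*{The cores}
Let $\N_B$ be the set of points moved by at most $R$ by two elements of $\Lambda$ whose monodromies $a,b$ generate $B$. Then $\N=\bigcup_{B\in\B}\N_B$. On $\N_B$, the basis $1,a,b,ab$ has norms at most $e^R$. So $U\leq e^R$ on $\N$, and by Lemma \ref{equal} distinct sets $\N_B$ are at distance more than $2\ell$.

The pairs $(\sigma(a),\sigma(b))$ lie in finitely many $GL_2(\R)$-conjugacy classes, which depend only on $k$ and $g$. Such a pair has no common fixed point in $\H\cup\partial\H$. The larger of its two displacement functions is therefore proper and has a positive lower bound.

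Both $\iota_{\sigma\tau}f_\sigma(z)$ and $f_\tau(z)$ are moved by at most $R$ by $\tau(a)$ and $\tau(b)$. So properness gives $d_B\leq C$ on $\N_B$. The lower bound shows that $f_\sigma$ maps the ball of radius $R$ about $z\in\N$ onto a set of diameter at least $1/C$. By Montel's theorem, the mean of $\omega_\sigma$ on the ball of radius $R+1$ about $z$ is then at least some $c_1(k,g)>0$, for every $\sigma$.

Let $\N^+$ be the $(R+1)$-neighbourhood of $\N$. On it $U<J$. Let $G\geq0$ be the compactly supported radial kernel whose Laplacian is the uniform probability measure on the ball of radius $R+1$ minus the Dirac mass. The invariant functions $\psi_\sigma=G*(\omega_\sigma1_{\N^+})$ satisfy
\begin{equation}\label{psi}
0\leq\psi_\sigma\leq C,\qquad|\nabla\psi_\sigma|\leq C,\qquad\Delta\psi_\sigma\geq c_11_\N-\omega_\sigma1_{\N^+}.
\end{equation}

Let $\N'$ be the union of the $\N_B$ with $B$ direct, and $\N''=\N\setminus\N'$.

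\subsubsection*{Algebras which are not direct}
For such a $B$, take the first pair $\sigma\sim\tau$, in a fixed ordering, for which $\iota_{\sigma\tau}$ is antiholomorphic. From $\cosh^2\frac12d(z,w)=|z-\bar w|^2/(4\Im z\,\Im w)$ we get
$$\Delta\log\cosh^2\tfrac12d_{\sigma\tau}=\omega_\sigma+\omega_\tau .$$
So $F_B=\log\cosh^2\frac12d_{\sigma\tau}+\psi_\sigma+\psi_\tau$ satisfies $|\nabla F_B|\leq C$ and $\Delta F_B\geq2c_11_\N$.

The functions $\varphi_B=(1-d(\cdot,\N_B)/\ell)^+$ have disjoint supports. Lemma \ref{mean}(1), applied to the invariant field $\sum\varphi_B\nabla F_B$, gives
\begin{equation}\label{anti}
\m(1_{\N''})\leq C/\ell .
\end{equation}

\subsubsection*{Direct algebras}
On $f^{-1}(\Omega_B)$, put $A_{\sigma\tau}=\beta_{\sigma\tau}+\frac12(\psi_\sigma+\psi_\tau)$. We keep only the pairs for which $d_{\sigma\tau}$ does not vanish identically along the curve. By assumption there is at least one.

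Where $U<J$, we have $\Delta\beta_{\sigma\tau}\geq\frac12(\omega_\sigma+\omega_\tau)$. Where $U>J/2$, formula \eqref{beta} and Proposition \ref{mu} give $\Delta\beta_{\sigma\tau}\geq-\mu$. With \eqref{psi}, this yields
\begin{equation}\label{lap}
\Delta A_{\sigma\tau}\geq c_11_\N-\mu .
\end{equation}

We claim that, almost everywhere,
\begin{equation}\label{grad}
|\nabla A_{\sigma\tau}|\leq C\lambda\qquad\text{where }\beta_{\sigma\tau}\geq0 .
\end{equation}
Where $U<J$, we have $|\nabla\beta_{\sigma\tau}|\leq\coth\frac12d_{\sigma\tau}\leq\sqrt5$. Elsewhere we use \eqref{beta}. The number $|f_\sigma-f_\tau|$ is at least $|\tilde y_\sigma-\tilde y_\tau|$ and at least $(\tilde y_\sigma\tilde y_\tau)^{1/2}$. Hence it is at least $\frac15(\sqrt{\tilde y_\sigma}+\sqrt{\tilde y_\tau})^2$, and the gradient of its logarithm is at most $5\lambda$.

It remains to bound $|\nabla\log\tilde y_\sigma|$. On $\{m_v\leq t_v\}$ it is at most $1$. On $\{m_v>t_v,\ y_{\sigma_0}=m_v\}$ we have $\tilde y_\sigma=y_\sigma-y_{\sigma_0}+t_v$ and $\tilde y_\sigma\geq\tilde y_{\sigma_0}=t_v$. Since $|\nabla\log t_v|\leq2$, it is at most $4\lambda+2$ there. This proves \eqref{grad}.

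Take $\ell$ so large that $A_{\sigma\tau}<\ell/2$ on $\N_B$ and $\psi_\sigma\leq\ell/2$ everywhere. Let $\vartheta$ be a smooth concave function with $\vartheta'=1$ on $(-\infty,\ell/2]$, $\vartheta=0$ on $[\ell,\infty)$ and $\vartheta''\geq-4/\ell$. By \eqref{lap} and \eqref{grad}, the function $\Theta_B=\max\vartheta(A_{\sigma\tau})\leq0$ satisfies
$$\Delta\Theta_B\geq c_11_{\N_B}-\mu-C\lambda^2/\ell .$$
It vanishes outside $f^{-1}(T_B)$, and we extend it by zero to $\H$.

By Proposition \ref{sep}, the invariant function $\Theta=\sum_B\Theta_B$ has at most one non-zero term near each point. Hence $\Delta\Theta\geq c_11_{\N'}-\mu-C\lambda^2/\ell$. Lemma \ref{mean}(2), applied to $-\Theta$, gives
$$c_1\m(1_{\N'})\leq\m(\mu)+C\,\m(\lambda^2)/\ell .$$

Combining this with \eqref{anti} and Propositions \ref{mu} and \ref{lambda}, we obtain
$$\m(1_\N)\leq C/\ell+C_\ell J^{-1/2}.$$
Choose $\ell$ and then $J$ so that the right side is less than $c_0$, and finally choose $H$. This contradicts Proposition \ref{short}. So $f(\H)\subset\{d_B=0\}$ for some direct $B$, and $f(\Sb)\subset Z$.\qed

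\section{Fields of real multiplication}

\begin{proof}[Proof of Theorem A]
Suppose that $K$ occurs in genus $g$ and $\gap(K/k)>H$. After an isogeny, $\O_K$ acts on $A$. Let $L$ be the first homology group of a fibre. For a suitable basis of $L\otimes\Q$, the period map goes to $\Gamma\backslash\H^n$. By \cite{Bor} it extends to a non-constant map from the complete curve to $Y$. We have just shown that its lift lies in $\{d_B=0\}$ for some direct $B$.

The complex structure of every fibre then belongs to $B\otimes\R$. So the endomorphism algebra of every fibre contains the centralizer of $B$ in $\End_k(K^2)$, which has dimension $[K:k]^2>[K:k]$ over $k$. But a very general fibre has endomorphism algebra $K$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exc}]
The first statement is Theorem B for $k=\Q$, because a curve which contains an entire curve has geometric genus at most one.

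For the second, let $K$ have degree $n$ and satisfy $\gap(K/k)\leq H(k,g)$ for all its proper subfields $k$. There are only finitely many totally positive integers of degree at most $n$ and of bounded absolute trace. Start from $k_0=\Q$, and obtain $k_{i+1}$ by adjoining to $k_i$ an integer which realizes $\gap(K/k_i)$. There are finitely many possibilities at each step, and we reach $K$ in at most $\log_2n$ steps.
\end{proof}

For the last corollary we use the quantitative idempotent theorem of Green and Sanders \cite{GS}, in the form given in \cite{San}. Let $a$ be an integer-valued function on a finite abelian group $G$ with
$$\frac1{|G|}\sum_{\xi\in\widehat G}\Big|\sum_{j\in G}a(j)\xi(j)\Big|\leq t .$$
Then $a$ is an integer combination of at most $l(t)$ indicator functions of cosets of subgroups, where $l(t)$ does not depend on $G$.

\begin{proof}[Proof of Corollary \ref{cyclo}]
Theorem A gives an irrational totally positive integer $\alpha\in K$ of absolute trace at most $H=H(\Q,g)$. Write $\alpha=\sum_{j\in\Z/p}a(j)\zeta_p^j$ with $a(j)\in\Z$. The function $a$ is unique up to an additive constant, which we choose so that $|\sum a(j)|\leq p$. The other Fourier coefficients of $a$ are the conjugates of $\alpha$. So the theorem applies with $t=H+1$, and $a$ equals a constant $a_0$ outside a set of at most $l(H+1)$ points.

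The function $a$ is invariant under $\operatorname{Gal}(\Q(\zeta_p)/K)\subset(\Z/p)^\times$. As $\alpha$ is irrational, $a(j)\neq a_0$ for some $j\neq0$. The orbit of $j$ has $[\Q(\zeta_p):K]$ elements, so this index is at most $l(H+1)$.
\end{proof}

\begin{thebibliography}{BBE+24}

\bibitem[BT16]{BT1} B. Bakker and J. Tsimerman, \emph{$p$-torsion monodromy representations of elliptic curves over geometric function fields}, Ann. of Math. 184 (2016).

\bibitem[BT18]{BT2} B. Bakker and J. Tsimerman, \emph{The geometric torsion conjecture for abelian varieties with real multiplication}, J. Differential Geom. 109 (2018).

\bibitem[BBE+24]{BBE} M. Bonamy, N. Bousquet, L. Esperet, C. Groenland, C.-H. Liu, F. Pirot and A. Scott, \emph{Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces}, J. Eur. Math. Soc. 26 (2024).

\bibitem[Bor72]{Bor} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).

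\bibitem[BHC62]{BHC} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962).

\bibitem[Bru16]{Bru} Y. Brunebarbe, \emph{A strong hyperbolicity property of locally symmetric varieties}, arXiv:1606.03972.

\bibitem[CRT17]{CRT} B. Cadorel, E. Rousseau and B. Taji, \emph{Hyperbolicity of singular spaces}, arXiv:1710.08832.

\bibitem[Ell01]{Ell} J. S. Ellenberg, \emph{Endomorphism algebras of Jacobians}, Adv. Math. 162 (2001).

\bibitem[Fre80]{Fre} E. Freitag, \emph{Eine Bemerkung zur Theorie der Hilbertschen Modulmannigfaltigkeiten hoher Stufe}, Math. Z. 171 (1980).

\bibitem[GS08]{GS} B. Green and T. Sanders, \emph{A quantitative version of the idempotent theorem in harmonic analysis}, Ann. of Math. 168 (2008).

\bibitem[GHX26]{GHX} B. Guo, L. Hou and S.-Y. Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.

\bibitem[HT06]{HT} J.-M. Hwang and W.-K. To, \emph{Uniform boundedness of level structures on abelian varieties over complex function fields}, Math. Ann. 335 (2006).

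\bibitem[LL23]{LL} Y. H. J. Lam and D. Litt, \emph{Geometric local systems on the projective line minus four points}, preprint (2023).

\bibitem[LY26]{LY} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem[McQ98]{McQ} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).

\bibitem[Mes91]{Mes} J.-F. Mestre, \emph{Familles de courbes hyperelliptiques \`a multiplications r\'eelles}, in Arithmetic algebraic geometry, Progr. Math. 89 (1991).

\bibitem[Nad89]{Nad} A. M. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. 129 (1989).

\bibitem[OSZ18]{OSZ} M. Orr, A. N. Skorobogatov and Yu. G. Zarhin, \emph{On uniformity conjectures for abelian varieties and K3 surfaces}, arXiv:1809.01440.

\bibitem[RT15]{RT} E. Rousseau and F. Touzet, \emph{Curves in Hilbert modular varieties}, arXiv:1501.03261.

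\bibitem[San20]{San} T. Sanders, \emph{Bounds in Cohen's idempotent theorem}, J. Fourier Anal. Appl. 26 (2020).

\bibitem[TTV91]{TTV} W. Tautz, J. Top and A. Verberkmoes, \emph{Explicit hyperelliptic curves with real multiplication and permutation polynomials}, Canad. J. Math. 43 (1991).

\end{thebibliography}

\end{document}
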